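# An integer lift of the Rokhlin homomorphism via O(2)-equivariant Floer K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Rokhlin homomorphism on the three-dimensional homology cobordism group is the mod 2 reduction of an integer-valued homomorphism. For the proof, we convert the Pin(2)-equivariant Seiberg–Witten Floer spectrum of an arbitrary homology sphere into an O(2)-equivariant module over mod 2 K-theory. We then compare the homotopy fixed point spectral sequences of the circle and of a reflection. As an application, a high-dimensional manifold, compact or not, is triangulable exactly when its Kirby–Siebenmann class has an integral lift.

## 1. Introduction

Galewski–Stern [GS] and Matumoto [Mat] showed that the triangulation of high-dimensional manifolds is governed by the Rokhlin homomorphism $\mu\colon\Theta^3_{\mathbb Z}\to\mathbb Z/2$ on the homology cobordism group. Manolescu [Ma16] disproved the triangulation conjecture by showing that no class with $\mu=1$ has order two. Such classes were shown to have infinite order for Seifert spheres by Saveliev [Sa], and for sums of almost-rational plumbed spheres by Dai and Stoffregen [DS]. Recently Lin, Liu, Lu, Shi and Xu proved that every class with $\mu=1$ has infinite order. We know their work only through the account in [MLN], and we do not use it.

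A stronger question is whether $\mu$ lifts to a homomorphism to $\mathbb Z$. This does not follow from the absence of torsion: the surjection $\mathbb Z[1/3]\to\mathbb Z/2$ has no such lift. The familiar integer lifts each lack one of the required properties. The Casson invariant is not a homology cobordism invariant, the Neumann–Siebenmann invariant is defined only for plumbed manifolds, and Manolescu's $\beta$ is not additive. In this article we obtain the following.

**Theorem 1.1.** *There is a homomorphism $\tilde\mu\colon\Theta^3_{\mathbb Z}\to\mathbb Z$ such that $\tilde\mu\equiv\mu \pmod 2$ and $\tilde\mu(\Sigma(2,3,5))=1$.*

**Corollary 1.2.** *We have $\Theta^3_{\mathbb Z}=\mathbb Z[\Sigma(2,3,5)]\oplus\ker\tilde\mu$, and $\mu$ vanishes on the second summand. A class with $\mu=1$ has infinite order and is divisible by only finitely many integers.*

**Corollary 1.3.** *Let $M$ be a topological manifold without boundary, either of dimension at least six or closed of dimension five. Then $M$ is triangulable if and only if its Kirby–Siebenmann class lifts to $H^4(M;\mathbb Z)$.*

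For closed $M$, this criterion already follows from the theorem of Lin–Liu–Lu–Shi–Xu. That deduction uses finite generation of homology, which is unavailable for open manifolds.

A similar symmetry appears in the work of Kang, Park and Taniguchi [KPT]. For a double-branched cover, the deck transformation turns the element $j\in\operatorname{Pin}(2)$ into an involution $I$, and the Floer spectrum acquires an $O(2)$-action. They determine the $I$-fixed part from the $S^1$-equivariant theory using two principles of Smith theory. An equivariant map that is a nonequivariant equivalence is a 2-adic equivalence on fixed points, and a rank count after localization forces a spectral sequence to collapse.

A general homology sphere has no deck transformation. We produce the involution $I$ by twisting the coefficients instead. Analogous arguments then provide the coefficient ring (Lemma 3.2), the splitting of modules (Lemma 3.3), and the product (Proposition 4.3). The outcome is the following statement, whose terms are recalled in Section 3.1.

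**Theorem 1.4.** *To each marked $\operatorname{Pin}(2)$-spectrum $X$ one can assign an even integer $m(X)$ that is invariant under local equivalence and satisfies*
$$m(X\wedge X')=m(X)+m(X'),\qquad m(S^{\mathbb H})=2 .$$

We read off $m(X)$ from a zigzag of differentials. This follows the standard complexes and the pivotal homomorphism of Dai, Hom, Stoffregen and Truong [DHST]. Local equivalence is due to Stoffregen [St1], and K-theory of Floer spectra was used by Manolescu [Ma14]. The evenness of $m$ comes from the formal inverse $s\mapsto s+s^2+\cdots$ in mod 2 K-theory, which detects the parity of an exponent.

## 2. Some algebraic facts

Throughout, $\mathbb F=\mathbb F_2$ and "graded" means $\mathbb Z/2$-graded.

### 2.1. Pairs of spectral sequences

A *spectral sequence* on a finite-dimensional graded space $W$ is a chain of graded subspaces
$$0=B_0\subset B_1\subset\cdots\subset B_\infty\subset Z_\infty\subset\cdots\subset Z_1\subset Z_0=W,$$
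where $B_\infty=\bigcup B_r$ and $Z_\infty=\bigcap Z_r$, together with homogeneous isomorphisms $d_r\colon Z_{r-1}/Z_r\to B_r/B_{r-1}$. Its pages are $E_r=Z_{r-1}/B_{r-1}$.

A homogeneous basis is *normal* if each $B_r$ and $Z_r$ is spanned by part of it and each $d_r$ matches basis vectors. If $d_rg=g'$, we draw an *arrow of length $r$* from $g$ to $g'$. The remaining basis vectors are *survivors*. Every spectral sequence has a normal basis.

A *bispectral space* is a space $W$ with two spectral sequences, of types $s$ and $q$, where $d^s_r$ is odd and $d^q_r$ has degree $r+1$. Morphisms are even linear maps that preserve both chains and commute with all $d_r$. A *weighting* is an additional $\mathbb Z$-grading for which all the subspaces are homogeneous, $d_r^s$ raises weight by $r$, and $d_r^q$ preserves weight.

A *string* is a bispectral space with a basis that is normal for both types, and whose arrows form a single path. The types alternate along the path, and the survivors are its ends. Every string has a weighting, unique up to translation among those making the basis homogeneous.

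In each degree, a bispectral space consists of two flags, and the $d_r$ identify pairs of distinct subquotients. It is thus a representation of a bunch of chains, and the following classification applies.

**Theorem 2.1** ([NR], [Bo], [CB]; see also [BD]). *Every bispectral space is a direct sum of indecomposables with local endomorphism rings, uniquely up to isomorphism. An indecomposable is either a string or has $E^s_\infty=E^q_\infty=0$. Strings are indecomposable. Two strings are isomorphic exactly when their paths are isomorphic, preserving types, lengths, directions and degrees. The same holds for weighted spaces.*

### 2.2. Tensor products and the invariant $\ell$

Put $I=1+d_1^q$, an involution of $W$. We make $W\otimes W'$ a bispectral space as follows.

- In type $s$, use the Künneth isomorphism and the Leibniz rule on every page.
- In type $q$, put $d_1=1+I\otimes I$. Then $E_2=E_2(W)\otimes E_2(W')$, since $\mathbb F[\mathbb Z/2]$-modules are sums of trivial and free modules. Use the Leibniz rule on all later pages.

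The dual $W^*$ carries the transposed differentials. Both constructions respect weightings.

Call $W$ *based* if the even part of $E^s_\infty$ is one-dimensional and the summand $S(W)$ carrying it is a string whose other end is a $q$-survivor. A single vertex is allowed. We then define
$$\ell(W)=\operatorname{weight}(q\text{-end})-\operatorname{weight}(s\text{-end}).$$
Modulo 2, this is the total length of the $s$-arrows of $S(W)$. A morphism is *local* if it is nonzero on the even part of $E^s_\infty$.

**Lemma 2.2.**

1. *If $E_\infty^s(W)$ is one-dimensional in each degree and $W$ is isomorphic to its shift $W[1]$, then $W$ is based.*
2. *If $W,W'$ are based and there are local morphisms in both directions, then $S(W)\cong S(W')$.*
3. *If $S,S'$ are based strings, then $S\otimes S'$ is based and $\ell(S\otimes S')=\ell(S)+\ell(S')$.*

*Proof.* (1) Otherwise one string $S$ contains both $s$-survivors, and $S\cong S[1]$ by uniqueness of the decomposition. The corresponding isomorphism of paths exchanges the two ends. The path begins and ends with $q$-arrows, so it has a middle arrow. Exchanging the ends reverses this arrow, a contradiction.

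(2) The composite $S(W)\to S(W')\to S(W)$ is local. It is therefore not nilpotent, so it is invertible. Since $S(W')$ is indecomposable, the claim follows.

(3) Choose weightings of $S$ and $S'$. In each type, $E_\infty(S\otimes S')$ is one-dimensional, and its weight is the sum of the weights of the corresponding ends. By the weighted form of Theorem 2.1, a single weighted string joins these two survivors. ∎

## 3. Review of Floer spectra and O(2)-modules

### 3.1. Marked spectra

Let $G=\operatorname{Pin}(2)=S^1\cup jS^1$ and $C=G/S^1$. Let $\sigma$ be the real sign representation of $C$. A *space of type SWF* is a pointed finite $G$-CW complex whose $S^1$-fixed set is $G$-equivalent to some $S^{l\sigma}$, and on which $G$ acts freely elsewhere. We always desuspend it by $l\sigma$, so that its $S^1$-fixed set is $S^0$. Two such spectra are *locally equivalent* if there are stable $G$-maps in both directions that are $G$-equivalences on $S^1$-fixed sets.

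**Theorem 3.1** (Manolescu [Ma14, Ma16], Stoffregen [St1, St2]). *The Floer spectrum of a homology sphere $Y$ is a formal desuspension $\Sigma^{-n\mathbb H}X$, where $X$ is as above, $n\in\frac12\mathbb Z$, and $2n\equiv\mu(Y)\pmod 2$. Declare $(X,n)\sim(X',n')$ when $n'-n\in\mathbb Z$ and $\Sigma^{(n'-n)\mathbb H}X$ is locally equivalent to $X'$. The class of $(X,n)$ is a homology cobordism invariant, and connected sum corresponds to $(X\wedge X',n+n')$.*

Let $\mathcal F$ be the thick subcategory of finite $G$-spectra generated by $G_+$. It is a tensor ideal closed under duality. A *marked spectrum* is a finite $G$-spectrum $X$ with an isomorphism $S^0\cong X$ in the quotient by $\mathcal F$. Smash products and duals $DX$ of marked spectra are marked.

The spectra above are marked by the inclusion of the $S^1$-fixed set. Their local equivalences preserve markings up to a $C$-equivariant self-equivalence of $S^0$. We use this last condition to define local equivalence of marked spectra in general.

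### 3.2. The coefficient ring

From now on all actions are regarded as Borel actions. Let $K$ be 2-adic complex K-theory, and use Bott periodicity to make homotopy groups $\mathbb Z/2$-graded. We have $\pi_0K^{hC}=\mathbb Z_2[x]/(x^2-1)$ and $\pi_1K^{hC}=0$.

Hahn and Wilson [HW] proved that the quotient of an even $\mathbb E_2$-ring by any even-degree element is an $\mathbb E_1$-algebra over it, even if that element is a zero divisor. Applying this to $1+x$, we obtain an associative $K$-algebra with $C$-action
$$R=\operatorname{Cone}(1+x\colon K\to K).$$
Its underlying ring $k=K/2$ has homotopy $\mathbb F$, in even degree. Hence all $k$-modules are free, and $k$ has Künneth and universal coefficient isomorphisms. Let $a\colon S^0\to S^\sigma$ be the inclusion.

**Lemma 3.2.** *The homotopy fixed point spectral sequence of $R$ collapses. Thus $\mathcal O=\pi_*R^{hC}$ is a complete filtered ring with associated graded $\mathbb F[q]$, where $q\in\mathcal O$ is odd. Moreover $q=ay$ for an equivalence of $R$-modules $y\colon\Sigma^{-1}R\to S^{-\sigma}\wedge R$.*

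*Proof.* We have $\pi_0R^{hC}=\mathbb Z_2$. Under the Thom isomorphism, $a^2$ acts by $1-x=2$. So $a$ is not nilpotent, and the Tate spectrum $R^{tC}$ is nonzero.

The Tate spectral sequence starts with the graded field $\mathbb F[q^{\pm1}]$. A nonzero differential would hit a unit and force $R^{tC}=0$, so there is none. The homotopy fixed point spectral sequence injects into it, and so collapses too.

The class $q$ has filtration exactly one. Hence $q=ay$, where $y$ restricts to a generator when the action is forgotten. The module map defined by $y$ is equivariant and is a nonequivariant equivalence, so it is an equivalence of Borel spectra. ∎

### 3.3. The two spectral sequences

Write $O(2)=S^1\rtimes\langle I\rangle$, identify $\langle I\rangle$ with $C$, and let $O(2)$ act on $R$ through $C$. An *$O(2)$-module* is an $O(2)$-equivariant left $R$-module $\mathcal W$ such that $W=\pi_*\mathcal W$ is finite-dimensional. Put
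$$H_s=\pi_*\mathcal W^{hS^1},\qquad H_q=\pi_*\mathcal W^{hC}.$$

The first is a module over $k^*(\mathbb{CP}^\infty)=\mathbb F[[s]]$, where $s$ is the K-theory Euler class. The element $I$ acts on it semilinearly, with
$$s\longmapsto\bar s=s/(1+s).\tag{3.1}$$
The second is an $\mathcal O$-module. The circle action and the splitting $S^1_+\simeq S^0\vee S^\sigma$ give a $C$-equivariant map $c\colon S^\sigma\wedge\mathcal W\to\mathcal W$.

For $t\in\{s,q\}$, the Thom isomorphism and Lemma 3.2 respectively give an exact couple
$$H_t\xrightarrow{\,t\,}H_t\longrightarrow W\xrightarrow{\,\partial\,}H_t .$$
Let $B_r$ be the image of $\ker t^r$, and let $Z_r=\partial^{-1}(t^rH_t)$. The group $H_t$ is the inverse limit of finite groups over the skeleta of the classifying space. Hence $\bigcap t^rH_t=0$, and $Z_\infty$ is the image of $H_t$.

This makes $W$ a bispectral space with $d_1^s=c$ and $d_1^q=1+I$. The two spectral sequences are the homotopy fixed point spectral sequences with their periodicities removed. Those are multiplicative, so any equivariant $K$-linear pairing $\mathcal W\wedge_K\mathcal W'\to\mathcal W''$ induces a morphism $W\otimes W'\to W''$.

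### 3.4. Two technical lemmas

In type $s$, let $\mathbf 1$ denote $k$ with trivial $S^1$-action. In type $q$, let $\mathbf 1$ denote $R$. The first lemma applies to modules for $S^1$ or $C$ alone.

**Lemma 3.3.** *Fix $t\in\{s,q\}$ and a normal basis of $W$ of type $t$. As a module for $S^1$ or $C$ respectively, $\mathcal W$ is a sum of suspensions of $\mathbf 1$, one for each survivor, and of $\operatorname{Cone}(t^r)$, one for each arrow of length $r$. The splitting can be chosen to induce the given basis.*

*Proof.* Survivors lift to $H_t$. For an arrow $g\to g'$ of length $r$, write $\partial g=t^{r-1}h$. After changing $h$ by an element of $\ker t^{r-1}$, we may assume that it reduces to $g'$.

Since $t^rh=0$, the class $h$ extends over $\operatorname{Cone}(t^r)$. The top generator maps to some $g''$ with $\partial g''=\partial g$. Changing the null-homotopy by a lift of $g-g''$ arranges $g''=g$. The sum of all these maps is equivariant and is a nonequivariant equivalence. ∎

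The second lemma is the source of the congruence in Theorem 1.1.

**Lemma 3.4.** *Let $\mathcal W$ be an $O(2)$-module such that $W$ is based. Suppose that:*

1. *$c$ acts as zero on $H_q[q^{-1}]$;*
2. *the even part of $H_s/\mathrm{torsion}$ has a generator $h$ with $Ih\equiv(1+\delta s)h \pmod{s^2}$.*

*Then $\ell(W)\equiv\delta\pmod 2$.*

*Proof.* We define a trace and compute it in two ways.

**Step 1: a secondary trace.** Let $M$ be a $k$-module with finite-dimensional homotopy, and let $I^*M$ be its twist by the action of $I$ on $k$. A *square* on $M$ consists of maps
$$\phi\colon M\to I^*M,\qquad \gamma\colon S^\sigma\wedge M\to M,$$
and a homotopy $\phi\gamma\simeq(I^*\gamma)(I\wedge\phi)$.

Split $M$ into an even and an odd part. Call a map between split modules *pure* if it is the sum of a map of even parts and a map of odd parts. Pure maps are closed under composition. Since $\pi_*k$ is even, the space of pure maps has the same components as the space of all maps, and its components are simply connected. The fundamental group of the space of all maps is the group of odd linear maps on homotopy.

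Choose paths from $\phi$ and $\gamma$ to pure maps. The given homotopy then becomes a path between two pure maps $S^\sigma\wedge M\to I^*M$. Closing this path through pure maps gives a loop, hence an even endomorphism $D$ of $\pi_*M$.

Changing the two paths by loops $\alpha,\beta$ changes $D$ by $[\gamma,\alpha]+[\phi,\beta]$. Changing the splitting has the same effect, because the identity between two splittings is homotopic to a pure map. So if an endomorphism $e$ of $\pi_*M$ commutes with $\phi$ and $\gamma$, the number
$$T_e=\operatorname{tr}(eD)\in\mathbb F$$
is well defined. Write $T$ for $T_{\mathrm{id}}$. We need two properties.

- **(T1)** Suppose $M=\bigoplus M_i$ and one of $\phi,\gamma$ is a direct sum of maps. Then the diagonal components form squares on the $M_i$. If $e$ projects onto some of the summands, $T_e$ is the sum of their values of $T$.
- **(T2)** Suppose a square is defined on a cofibre sequence $M'\to M\to M''$ that splits as $k$-modules. Then $T(M)=T(M')+T(M'')$.

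For (T1), choose the paths componentwise. For (T2), choose them within triangular matrices of maps, so that $D$ is triangular.

The equivariance of $c$ gives a square on $\mathcal W$ with $\phi=I$ and $\gamma=c$. Choose a decomposition $W=S(W)\oplus W'$, and let $e$ be the projection onto $S(W)$. It commutes with $c=d_1^s$ and with $I=1+d_1^q$, so $T_e$ is defined. For each type, we apply Lemma 3.3 to the union of the string basis and a normal basis of $W'$.

**Step 2: the circle.** In the splitting of type $s$, the map $c$ is a direct sum. Each diagonal component of $I$ is a semilinear $S^1$-equivariant self-map of its summand.

On $\mathbf 1$, such a map is a series $u\in k^0(\mathbb{CP}^\infty)$. The homotopy in its square is the restriction of $u$ to $\mathbb{CP}^1$, so $T$ is the coefficient of $s$ in $u$. By hypothesis (2), the $s$-end of $S(W)$ contributes $\delta$.

Now consider a summand $\operatorname{Cone}(s^r)$. Its group $H_s$ is a quotient of that of the bottom cell. The self-map is therefore induced by a map of cofibre sequences, given by series $u,u'$ on the two cells. By (3.1) these satisfy $u'=u(1+s)^{\pm r}$. Hence (T2) gives
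$$T=r\,u(0).$$
Here $u(0)$ is the diagonal entry of $I$ at the target of the arrow.

Summed over the arrows of length $r$ in $S(W)$, these entries give the trace of $I$ on $e(B_r/B_{r-1})$. In characteristic two, the trace of an involution equals the dimension, which is the number of such arrows. Therefore (T1) gives
$$T_e=\delta+\ell(W)\pmod 2 .$$

**Step 3: the reflection.** In the splitting of type $q$, the map $I$ is a direct sum, and each diagonal component of $c$ is $C$-equivariant.

On $\mathbf 1$, Lemma 3.2 identifies such a component with an odd element $\lambda\in\mathcal O$. The square depends only on the restriction of $\lambda$ to $\mathbb{RP}^1\subset BC$, that is, on $\lambda$ modulo $q^2$. So $T$ depends only on whether $\lambda$ has filtration exactly one. At the $q$-end of $S(W)$, hypothesis (1) gives $\lambda=0$, and the contribution vanishes.

On $\operatorname{Cone}(q^r)$, the component of $c$ is again induced by a map of cofibre sequences, with entries $\lambda,\lambda'$. These intertwine multiplication by $q^r$. Since $\operatorname{gr}\mathcal O$ is a domain, they have the same filtration. By (T2) their contributions cancel. Hence $T_e=0$, and comparison with Step 2 proves the lemma. ∎

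## 4. The O(2)-homotopy type and the proof of Theorem 1.1

### 4.1. Construction of the O(2)-action

For a finite $G$-spectrum $X$, put $V(X)=\pi_*(k\wedge X)$. It has commuting operators $c$ and $j$ with $c^2=0$ and $j^2=1$. The action of $j$ on $k$ plays no role here, since a unital $K$-linear self-map of $K/2$ is homotopic to the identity.

Identify $\mathbb Z/4$ with $\langle j\rangle$, and define
$$P=\operatorname{Cone}\bigl(G_+\to (G/\langle j\rangle)_+\bigr).$$

**Lemma 4.1.** *The space $V(P)$ has a basis $t_0,t_1,ct_0,ct_1$, where $t_i$ has degree $i\in\mathbb Z/2$ and $jt_i=t_i+ct_{i+1}$.*

*Proof.* The quotient $G/\langle j\rangle$ is a circle, doubly covered by each component of $G$. So $\tilde H_*(P;\mathbb F)$ has dimension two in each of degrees 1 and 2, and it is naturally isomorphic to $V(P)$.

The element $j$ exchanges the two generators of $H_2$. Let $p\in H_1$ be the relative class of the arc joining $1$ to $j$ through their common image. Then $p+jp$ joins $1$ to $-1$, and it is homologous to the circle $G/\langle j\rangle$. Hence $1+j$ has rank two.

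The $S^1$-equivariant $k$-cohomology of $G/\langle j\rangle=S^1/\{\pm1\}$ is $\mathbb F[s]/s^2$, and that of $G$ is $\mathbb F^2$. The map between them has rank one. Hence the $S^1$-equivariant cohomology of $P$ has dimension one in each parity. By Lemma 3.3 and duality, $V(P)$ is free over $\mathbb F[c]/c^2$, on one generator $t_i$ of each parity.

By nilpotence, $(1+j)t_i$ is a multiple of $ct_{i+1}$, and so $1+j$ kills both $ct_i$. Since $1+j$ has rank two, both multiples are nonzero. ∎

Let $\tilde G\subset G\times G$ consist of the pairs lying in the same component of $G$. The diagonal circle $\Delta$ is normal in $\tilde G$, and $(j,j)^2\in\Delta$. Thus
$$\tilde G/\Delta\cong O(2),$$
with circle $1\times S^1$ and reflection $I=(j,j)$.

Let $\tilde G$ act on $P$ through the first factor, on $X$ through the second, and on $R$ through $C$. Define
$$\mathcal W(X)=F(P,R\wedge X)^{h\Delta},\qquad W(X)=\pi_*\mathcal W(X).$$
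The preimage of $\langle I\rangle$ in $\tilde G$ is the diagonal copy of $G$. Therefore
$$H_q(X)=\pi_*F(P,R\wedge X)^{hG}.\tag{4.1}$$
Let $\mathbb F[\zeta]=\mathbb F\oplus\mathbb F\zeta$, with $\zeta$ odd and $\zeta^2=1$.

**Lemma 4.2.** *The spectrum $\mathcal W(X)$ is an $O(2)$-module, and*
$$W(X)\cong V(X)\otimes\mathbb F[\zeta],\qquad I=(1+\zeta c)j.$$
*Both spectral sequences on $W(S^0)$ have zero differentials. Moreover, $\dim E^q_\infty W(P\wedge P)=8$.*

*Proof.* The homotopy of $F(P,k\wedge X)$ is $\operatorname{Hom}(V(P),V(X))$, and the circle operator of $\Delta$ is $\varphi\mapsto c\varphi+\varphi c$. This complex is acyclic by Lemma 4.1. Lemma 3.3 therefore identifies $W(X)$ with the space of $c$-linear maps $\varphi$, on which $I$ acts by conjugation with $j$. The assignment $\varphi\mapsto\varphi(t_0)+\zeta\varphi(t_1)$ gives the stated formula.

The circle in $O(2)$ acts trivially on $\mathcal W(S^0)$, which settles type $s$. For type $q$, invert $q$, or equivalently $a$, in (4.1). The term $G_+$ in $P$ disappears, leaving
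$$H_q(X)[q^{-1}]\cong\pi_*(R\wedge X)^{h\mathbb Z/4}[a^{-1}].$$
Cells with proper isotropy in $\mathbb Z/4$ are killed by $a$. So the right side depends only on the $\mathbb Z/4$-fixed set.

We have $\pi_0R^{h\mathbb Z/4}=\mathbb Z_2[i]$, and $a^2$ acts on it by 2. Hence $E^q_\infty W(S^0)\neq0$. Since $W(S^0)$ is two-dimensional, it supports no differential.

Finally, $\mathbb Z/4$ fixes exactly two points of $G/\langle j\rangle$. The fixed set of $P\wedge P$ is thus a wedge of four copies of $S^0$, which gives the last claim. ∎

### 4.2. Products and duality

Let $u_0,u_1\in W(S^0)$ be the functionals on $V(P)$ dual to $t_0,t_1$ in the basis of Lemma 4.1.

**Proposition 4.3.** *There are natural $O(2)$-equivariant products*
$$\mathcal W(X)\wedge_K\mathcal W(X')\to\mathcal W(X\wedge X')$$
*satisfying $u_iu_{i'}=u_{i+i'}$. They induce isomorphisms of bispectral spaces*
$$W(X)\cong W(X)[1],\qquad W(DX)\cong W(X)^*.$$

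*Proof.* Any class $\nu\in H_q(P\wedge P)$ of degree zero is a $G$-map $P\to R\wedge P\wedge P$. It defines a $\tilde G$-equivariant product
$$F(P,R\wedge X)\wedge_K F(P,R\wedge X')\to F(P\wedge P,R\wedge X\wedge X')\to F(P,R\wedge X\wedge X').$$
Taking $\Delta$-homotopy fixed points gives a product on $\mathcal W$. We must choose $\nu$ correctly.

Identify $V(P\wedge P)$ with $V(P)^{\otimes2}$ by dualizing the external product in cohomology. By Lemmas 4.1 and 4.2,
$$W(P\wedge P)=\mathbb F[\zeta_0,\zeta_1,\zeta_2,c_1,c_2]/(\zeta_i^2-1,\ c_i^2).$$
Here $\zeta_1^i$ and $\zeta_2^i$ represent $t_i$ in the two factors. The involution $I$ is multiplication by
$$\bigl(1+\zeta_0(c_1+c_2)\bigr)(1+\zeta_1c_1)(1+\zeta_2c_2).$$
Put $\epsilon_i=\zeta_0+\zeta_i$, so that $\epsilon_i^2=0$. Then $d_1^q$ is multiplication by
$$\epsilon_1c_1+\epsilon_2c_2+(1+\epsilon_1\epsilon_2)c_1c_2 .$$

The images of $1,\epsilon_1,\epsilon_2,c_1,c_2,\epsilon_1c_1$ are independent over $\mathbb F[\zeta_0]$. Hence $d_1^q$ has rank at least 12 on a space of dimension 32, and $\dim E_2^q\le8$. By Lemma 4.2, the spectral sequence collapses at $E_2$.

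The even element $\epsilon_1\epsilon_2+\epsilon_1c_1$ is a $d_1^q$-cycle, so it lifts to a class $\nu\in H_q(P\wedge P)$. Its part without $c_1$ or $c_2$ is
$$\epsilon_1\epsilon_2=\sum_{i,i'}\zeta_0^{i+i'}\zeta_1^i\zeta_2^{i'}.$$
Evaluating against the external products $u_i\times u_{i'}$ gives $u_iu_{i'}=u_{i+i'}$.

Now consider multiplication by $u_1$ on $W(X)$, and the pairing
$$W(X)\otimes W(DX)\to W(S^0)\to\mathbb F$$
given by evaluation followed by the coefficient of $u_0$. Both are compatible with the spectral sequences. For $X=S^0$, the first is bijective and the second is perfect.

These two properties make sense for any dualizable $K$-module with $S^1$-action in place of $K\wedge X$. They pass to cofibres and retracts by the five lemma. By the Thom isomorphism, every $S^1$-orbit gives a $K$-module built from copies of $K$. So both properties hold for all finite $X$. A bijective morphism is an isomorphism on every page, which finishes the proof. ∎

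### 4.3. Proof of Theorem 1.4

For $X=G_+$, both $H_s$ and $H_q$ are finite. Hence the functors $H_t(-)[t^{-1}]$ vanish on $\mathcal F$. A marking of $X$ therefore gives isomorphisms
$$H_s(X)[s^{-1}]\cong\mathbb F((s))\{u_0,u_1\},\qquad H_q(X)[q^{-1}]\cong H_q(S^0)[q^{-1}].\tag{4.2}$$
The first respects $I$ and products, and the second respects $c$.

In particular, $E^s_\infty W(X)$ has dimension one in each degree. By Proposition 4.3 and Lemma 2.2(1), $W(X)$ is based. Write $S(X)=S(W(X))$.

The image of the even part of $H_s(X)$ under (4.2) is $s^{-\delta(X)}\mathbb F[[s]]u_0$ for a unique integer $\delta(X)$. Define
$$m(X)=\delta(X)+\ell(W(X)).$$

**Evenness.** The map $c$ is zero for $S^0$, so it vanishes on $H_q(X)[q^{-1}]$. By (3.1),
$$I(s^{-\delta}u_0)=(1+s)^{\delta}s^{-\delta}u_0,\qquad \delta=\delta(X).$$
Lemma 3.4 now gives $\ell(W(X))\equiv\delta(X)$. Thus $m(X)$ is even.

**Invariance.** A $C$-equivariant self-equivalence of $S^0$ acts as the identity on $\mathbb F((s))u_0$. Local equivalences therefore give inclusions of lattices in both directions, so they preserve $\delta$. They then induce local morphisms of bispectral spaces, and Lemma 2.2(2) shows that they preserve $\ell$.

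**Additivity.** The product is bilinear over $s$, and $u_0^2=u_0$. Hence
$$\delta(X\wedge X')\ge\delta(X)+\delta(X').$$
The perfect pairing on $E^s_\infty$ shows that lattice generators for $X$ and $DX$ pair to a unit. So $\delta(DX)=-\delta(X)$. Applying the inequality to the duals proves that $\delta$ is additive.

Consequently the product of two even lattice generators is again a generator. This means that the morphism
$$S(X)\otimes S(X')\to W(X\wedge X')$$
is local. Apply this to $DX$ and $DX'$, and dualize using Proposition 4.3. The result is a local morphism in the opposite direction. Lemma 2.2(2) and (3) show that $\ell$ is additive.

**Normalization.** The space $W(S^{\mathbb H})$ is two-dimensional and equals its own $E^s_\infty$, so $\ell=0$. Under the Thom isomorphism, $S^0\to S^{\mathbb H}$ induces multiplication by $s\bar s$. Hence $\delta=2$ and $m(S^{\mathbb H})=2$. ∎

### 4.4. Proof of Theorem 1.1

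For $SWF(Y)=\Sigma^{-n\mathbb H}X$, put
$$\tilde\mu(Y)=m(X)-2n .$$
By Theorem 1.4, this depends only on the class of $(X,n)$ and is additive. By Theorem 3.1, it defines a homomorphism $\Theta^3_{\mathbb Z}\to\mathbb Z$. Since $m(X)$ is even,
$$\tilde\mu(Y)\equiv2n\equiv\mu(Y)\pmod2 .$$
For $\Sigma(2,3,5)$ one has $X=S^0$ and $n=-\tfrac12$ [Ma14], so $\tilde\mu=1$. ∎

**Example 4.4.** Let $X$ be the unreduced suspension of $G$. As an $S^1$-spectrum it is the wedge of $S^{\mathbb C}$ and a free cell, so $\delta(X)=1$. The space $V(X)$ has an odd generator $v$ and even generators $b,b'$. The only nonzero values of $c$ and $1+j$ on this basis are
$$cv=b',\qquad (1+j)b=b'.$$
By Lemma 4.2, the string $S(X)$ is
$$b\ \xrightarrow{\ d_1^q\ }\ b'\ \xleftarrow{\ d_1^s\ }\ v+\zeta b .$$
Hence $\ell=-1$ and $m(X)=0$.

The Floer spectra of $\Sigma(2,3,11)$ and $\Sigma(2,3,7)$ are given by this $X$, with $n=0$ and $n=\tfrac12$ respectively [Ma14]. Thus
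$$\tilde\mu(\Sigma(2,3,11))=0,\qquad \tilde\mu(\Sigma(2,3,7))=-1 .$$

## 5. Concluding remarks

### 5.1. Splitting and triangulations

*Proof of Corollary 1.2.* The homomorphism $n\mapsto n[\Sigma(2,3,5)]$ is a section of $\tilde\mu$, and $\ker\tilde\mu\subset\ker\mu$. If $\mu(Y)=1$, then $\tilde\mu(Y)\ne0$. So $Y$ has infinite order, and any integer dividing $[Y]$ divides $\tilde\mu(Y)$. ∎

*Proof of Corollary 1.3.* By [GS] and [Mat], $M$ is triangulable exactly when its Kirby–Siebenmann class lies in the image of
$$\mu_*\colon H^4(M;\Theta^3_{\mathbb Z})\to H^4(M;\mathbb Z/2).$$
By Theorem 1.1, $\mu$ factors through the reduction $\mathbb Z\to\mathbb Z/2$. That reduction in turn factors through $\mu$, via the Poincaré sphere. The two coefficient homomorphisms therefore have the same image in $H^4(M;\mathbb Z/2)$. ∎

### 5.2. Further questions

The values in Example 4.4 agree with those of $\beta$. We have not determined whether $\tilde\mu=\beta$ for all Seifert homology spheres. We also do not know whether $\tilde\mu$ satisfies an inequality for spin cobordisms with nonzero intersection form.
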